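# Strong weight complex functors: existence for every filtered enhancement, and a counterexample to Bondarko's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schnürer constructed a strong weight complex functor for a bounded weight structure on a triangulated category with a filtered enhancement satisfying an extra axiom. We remove both boundedness and the extra axiom. We also show that the enhancement cannot be removed, which disproves Bondarko's conjecture that strong weight complex functors always exist. The same construction gives a bounded t-structure with no realization functor, and solves a problem of Schwede.

## 1. Introduction

Let $\mathcal T$ be a triangulated category with a weight structure $w$ and heart $H$. Bondarko [Bo, §3] constructed the weak weight complex functor $WC:\mathcal T\to K_{\rm weak}(H)$. Its target is the category of complexes over $H$ modulo chain maps of the form $dx+yd$. A *strong weight complex functor* is an exact functor to the homotopy category $K(H)$ that lifts $WC$ compatibly with translation; see [S, Def. 5.7] for the sign convention. Bondarko conjectured that one always exists [Bo, Conj. 3.3.3].

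### Previous results

- Following a sketch of Beilinson and Bondarko [Bo, §8.4], Schnürer [S, Thm. 1.3] proved existence under three hypotheses: $w$ is bounded, there is an f-category over $\mathcal T$ in the sense of [Be], and this f-category satisfies a new axiom (fcat7). He left open whether (fcat7) can be removed. Modoi [Mo] showed that stable derivators give f-categories.
- Sosnilo [So] proved existence for bounded weight structures on stable ∞-categories. Aoki [A] gave a monoidal refinement.
- The completion theory of Nikolaus and Pützstück [NP] covers unbounded weight structures on stable ∞-categories, with the heart replaced by its idempotent completion.

To my knowledge, the conjecture for general triangulated categories has remained open.

### New results

**Theorem A.** *If there is an f-category over $\mathcal T$, then every weight structure on $\mathcal T$ has a strong weight complex functor. Neither boundedness nor (fcat7) is needed.*

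If $w$ is bounded, then $H$ generates $\mathcal T$, so the functor lands in $K^b(H)$ up to isomorphism. Thus Theorem A contains Schnürer's theorem.

**Theorem B.** *Bondarko's conjecture is false. There is a triangulated category with a bounded weight structure that has no strong weight complex functor, although $\operatorname{Hom}(H,\Sigma^nH)=0$ for all $n\neq0$. It can be chosen to have finite Hom-sets, or to be linear over any prescribed field.*

By Theorem A, these categories have no filtered enhancement at all.

**Theorem C.** *Let $p$ be any prime and $\Lambda=\mathbb F_p[\epsilon]/(\epsilon^2)$.*

1. *There is a triangulated category, generated by a tilting object with endomorphism ring $\Lambda$, that is not equivalent to $K^b(\operatorname{proj}\Lambda)$.*
2. *There is a triangulated category $\mathcal D$ with a bounded t-structure with heart $\operatorname{mod}\Lambda$ such that the inclusion of the heart extends to no exact functor $D^b(\operatorname{mod}\Lambda)\to\mathcal D$.*
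3. *There is a triangulated category with an object $X$ such that the cone $X/p$ of $p\cdot\mathrm{id}_X$ satisfies $p\cdot\mathrm{id}_{X/p}\ne0$.*

For odd $p$, part 3 solves the first open problem in [Sc].

Sections 2–3 prove Theorems B and C. Sections 4–6, which are independent of them, prove Theorem A.

Other triangulated categories without models are constructed in [MSS], [RV], [DM, HL] and [Z]. Our examples use a central element of the derived category of the dual numbers, of the kind described by Krause and Ye [KY]. Almost vanishing morphisms are also used in [C+], to alter the class of triangles; we alter the underlying additive category. The proof of Theorem A starts from the Beilinson–Bondarko idea of lifting objects to filtered objects with pure graded pieces.

### Conventions

"Triangulated" includes the octahedral axiom, and "triangle" means distinguished triangle. We use the weight conventions of [S]. Thus $\mathcal T^{w\le0}$ and $\mathcal T^{w\ge0}$ are closed under extensions, and
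$$\operatorname{Hom}(U,\Sigma L)=0\qquad(U\in\mathcal T^{w\ge0},\ L\in\mathcal T^{w\le0}).\tag{1.1}$$
A weight decomposition of $U$ shows that every morphism $U\to L$ factors through an object of $H$.

**Lemma 1.1.** *A strong weight complex functor exists if and only if there is an exact, weight-exact functor $t:\mathcal T\to K(H)$ whose restriction to $H$ is isomorphic to the inclusion.*

*Proof.* Let $S:K(H)\to K(H)^{\rm anti}$ be the exact equivalence of [S, §2.4], which negates all differentials.

Suppose $t$ is given. The functor $WC$ is built from weight decompositions, octahedra, and morphisms between them. Its translation isomorphism comes from rotating these data. Up to canonical isomorphism, the result is independent of all choices [S, 5.1–5.3]. An exact, weight-exact functor carries such data to data of the same kind. Hence
$$WC_{K(H)}\circ t\cong K_{\rm weak}(t|_H)\circ WC_{\mathcal T}$$
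as functors with translation. By [S, Prop. 5.9], $WC_{K(H)}$ is induced by $S$. Since $t|_H$ is isomorphic to the full embedding of $H$, the functor $St$ is a strong weight complex functor.

Conversely, let $St$ be a strong weight complex functor. It is weight-exact [S, Lemma 5.8]. If $e=dx+yd$ and $e'=dx'+y'd$ are composable chain maps, then $e'e=dh+hd$ with $h=y'dx+dx'y$. So the full functor $K(H)\to K_{\rm weak}(H)$ has square-zero kernel and reflects isomorphisms. It is also faithful on $H$. The isomorphism between $WC|_H$ and the inclusion therefore lifts to $K(H)$. ∎

## 2. Twisting a triangulated category

Let $\kappa$ be a field. Let $W$ be a ring with a central element $\varpi\ne0$ such that $\varpi^2=0$ and $W/\varpi W=\kappa$. Multiplication by $\varpi$ identifies $\kappa$ with $\varpi W$.

Let $\mathcal S$ be a triangulated category whose shift $\Sigma$ is an automorphism. Suppose we are given:

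- an additive functor $V$ from $\mathcal S$ to graded $\kappa$-vector spaces of finite total dimension, with $V^n\Sigma=V^{n+1}$;
- additive maps $\zeta:\operatorname{Hom}_{\rm gr}(VX,VY)\to\operatorname{Hom}_{\mathcal S}(X,Y)$, compatible with shifts, such that
$$g\,\zeta(a)\,f=\zeta(Vg\circ a\circ Vf),\qquad V\zeta(a)=0.\tag{2.1}$$

Define a category $\mathcal S_W$ as follows. An object is an object $X$ of $\mathcal S$ together with a homogeneous basis of $VX$. A morphism is a class of pairs $(f,A)$, where $f$ is a morphism of $\mathcal S$ and $A$ is a degree-preserving matrix over $W$ lifting the matrix of $Vf$. Classes are taken modulo the pairs
$$(\zeta(a),-\varpi a).$$
Addition and composition are componentwise. By (2.1) the displayed pairs form a shift-invariant ideal. So $\mathcal S_W$ is an additive category with an automorphism $\Sigma$, and $V$ is defined on it.

Choose a set-theoretic section $\kappa\to W$, $x\mapsto[x]$, with $[0]=0$ and $[1]=1$. Apply it to matrices entrywise, and put $\hat f=(f,[Vf])$. Each class has exactly one representative of this form. Thus
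$$\operatorname{Hom}_{\mathcal S}(X,Y)\to\operatorname{Hom}_{\mathcal S_W}(X,Y),\qquad f\mapsto\hat f,\tag{2.2}$$
is a bijection. It preserves zero and commutes with $\Sigma$, but need not respect sums or composites.

Call a matrix *plain* if its entries are $0$ or $1$, with at most one $1$ in each row and each column. Call $f$ plain if the matrix of $Vf$ is plain. Products of plain matrices are plain. Multiplying by a plain matrix only moves entries or replaces them by zero, so
$$\hat g\hat f=\widehat{gf}\quad\text{whenever $f$ or $g$ is plain.}\tag{2.3}$$

For two bases of $VX$, the morphism $\widehat{\mathrm{id}_X}$ between the corresponding objects is invertible, because a matrix that is invertible modulo $\varpi$ is invertible. By (2.3), these morphisms give the following.

**(∗)** If a diagram in $\mathcal S$ is plain for two choices of bases, the two resulting diagrams in $\mathcal S_W$ are isomorphic.

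Bases are always chosen separately at the vertices of a diagram, and $\Sigma X$ carries the basis of $X$.

**Lemma 2.1.** *For every octahedron in $\mathcal S$ there are bases at its six vertices making all its morphisms plain. In particular, the same holds for every triangle and every composable pair of morphisms.*

This is an instance of the structure theory of modules over special biserial algebras. We give a direct proof.

*Proof.* An octahedron on $X\xrightarrow fY\xrightarrow gZ$, with cones $C_f,C_g,C_{gf}$, unrolls to a chain of commutative squares
$$\cdots\to Y\to\{C_f,\ Z\}\to C_{gf}\to\{C_g,\ \Sigma X\}\to\Sigma Y\to\{\Sigma Z,\ \Sigma C_f\}\to\cdots.$$
Each pair in braces lists the two middle vertices of a square. Every shift of each of the six vertices occurs exactly once. The remaining morphisms of the octahedron are composites of the arrows in this chain. We order the pairs, as shown, so that the composite from a first entry to the next first entry is zero, and likewise for second entries.

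Applying $V^0$ gives vector spaces of finite total dimension and maps
$$M_j\xrightarrow{a_j}A_j\xrightarrow{a'_j}M_{j+1},\qquad M_j\xrightarrow{b_j}B_j\xrightarrow{b'_j}M_{j+1}\qquad(j\in\mathbb Z)$$
satisfying
$$a'_ja_j=b'_jb_j,\qquad a_{j+1}a'_j=0,\qquad b_{j+1}b'_j=0.$$
It suffices to find bases making any such system plain. We use induction on its total dimension.

Suppose $a'_ja_jm\ne0$ for some $m\in M_j$. The four vectors $m,\ a_jm,\ b_jm,\ a'_ja_jm$ span a subsystem that is plain in this basis. Choose a linear form $\lambda$ on $M_{j+1}$ with $\lambda(a'_ja_jm)=1$. By the relations, the forms $\lambda a'_ja_j,\ \lambda a'_j,\ \lambda b'_j,\ \lambda$ define a retraction onto this subsystem. Split it off and apply induction.

Otherwise $a'_ja_j=b'_jb_j=0$ for all $j$. Any two flags in a finite-dimensional vector space have a common adapted basis. Choose a basis of each $M_j$ adapted to both
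$$\operatorname{im}a'_{j-1}\subset\ker a_j\quad\text{and}\quad\operatorname{im}b'_{j-1}\subset\ker b_j.$$
The nonzero images of the basis vectors under $a_j$ are independent and lie in $\ker a'_j$. Extend them to a basis of $\ker a'_j$. Then add one preimage of each basis vector of $M_{j+1}$ lying in $\operatorname{im}a'_j$. This gives a basis of $A_j$. Do the same for $B_j$. All maps are now plain. ∎

Call $(\hat f,\hat g,\hat h)$ *standard* if $(f,g,h)$ is a triangle of $\mathcal S$ consisting of plain morphisms.

**Theorem 2.2.** *The sequences isomorphic to standard ones make $\mathcal S_W$ a triangulated category.*

*Proof.* First, every composable pair in $\mathcal S_W$ is isomorphic to a pair $(\hat f,\hat g)$ with $f$ and $g$ plain. Indeed, by (2.2) and Lemma 2.1, its image under $V$ is plain in suitable bases. Conjugating by the isomorphisms $\widehat{\mathrm{id}}$ changes the bases without changing these linear maps.

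*TR1.* Identity triangles are standard. Any morphism is isomorphic to some $\hat f$ with $f$ plain. Complete $f$ to a triangle in $\mathcal S$, and make that triangle plain by Lemma 2.1. By (∗), the first morphism of the resulting standard triangle is isomorphic to $\hat f$.

*TR2.* Let $(\hat f,\hat g,\hat h)$ be standard, with vertices $X,Y,Z$. Negate those basis vectors of $VX$ that are not killed by $Vf$. They are not hit by $Vh$, since $\Sigma f\circ h=0$. So $(g,h,-\Sigma f)$ is plain in the new basis. Let $\Delta$ be the diagonal matrix over $W$ with entry $-1$ at these vectors and $1$ elsewhere. The isomorphism $(\mathrm{id}_{\Sigma X},\Delta)$ identifies $(\hat g,\hat h,-\Sigma\hat f)$ with the new standard triangle. For the inverse rotation, use the basis vectors of $VZ$ not killed by $Vh$.

*TR3.* We may assume both triangles are standard. A commutative square $\hat b\hat f=\hat f'\hat a$ gives $bf=f'a$, by (2.3) and (2.2). Complete $(a,b)$ to a morphism $(a,b,c)$ of triangles in $\mathcal S$. By (2.3), $(\hat a,\hat b,\hat c)$ is a morphism of triangles in $\mathcal S_W$.

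*TR4.* We may assume the given pair is $(\hat f,\hat g)$ with $f,g$ plain. Choose an octahedron on $(f,g)$ in $\mathcal S$, make it plain by Lemma 2.1, and apply (2.2) to each of its morphisms. All commutativity relations persist by (2.3), and the four triangles are standard. By (∗), this is an octahedron on a pair isomorphic to $(\hat f,\hat g)$. This suffices, because TR1–TR3 make the triangle on a given morphism unique up to isomorphism. ∎

**Lemma 2.3.** *A bounded weight structure or t-structure on $\mathcal S$ gives one on $\mathcal S_W$, with the same underlying objects in each half. If $V$ vanishes on the heart, the heart is unchanged.*

*Proof.* By (2.2), a Hom-group vanishes in $\mathcal S_W$ exactly when it vanishes in $\mathcal S$. So each half is still the orthogonal of a shift of the other. In particular it is closed under finite sums and retracts. The decomposition triangles can be made plain by Lemma 2.1. Finally, the construction does not alter the full subcategory on which $V$ vanishes. ∎

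## 3. Proofs of Theorems B and C

Let $\Lambda$ be a commutative local ring with residue field $\kappa$ and maximal ideal $(\epsilon)\neq0$, where $\epsilon^2=0$. It is self-injective. Let $\mathcal S$ be $D^b(\operatorname{mod}\Lambda)$ or its subcategory $K^b(\operatorname{proj}\Lambda)$, and put $C=\operatorname{Cone}(\epsilon:\Lambda\to\Lambda)$. Then
$$E:=\operatorname{End}_{\mathcal S}(C)=\{(x,y)\in\Lambda^2: x\equiv y \bmod\epsilon\}\big/\Lambda\cdot(\epsilon,\epsilon).$$
This is a commutative local ring with residue field $\kappa$. Its maximal ideal is generated by $z=(\epsilon,0)\ne0$, and $z^2=0$.

**Lemma 3.1.** *If $f:X\to C$ is not a split epimorphism, then $zf=0$. If $g:C\to X$ is not a split monomorphism, then $gz=0$.*

*Proof.* The terms of $C$ are projective and injective. So the complexes $\operatorname{Hom}^\bullet(X,C)$ and $\operatorname{Hom}^\bullet(C,X)$ compute morphisms in $\mathcal S$. The supertrace makes them dual under the exact duality $\operatorname{Hom}_\Lambda(-,\Lambda)$. Hence $(f,g)\mapsto\operatorname{str}(fg)$ is a nondegenerate pairing on $\operatorname{Hom}(X,C)\times\operatorname{Hom}(C,X)$.

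If $f$ is not a split epimorphism, then $fg\in Ez$ for every $g$. Thus $zfg=0$ for every $g$, and so $zf=0$. The second claim is symmetric. ∎

Now consider the composition pairing
$$\operatorname{Hom}(X,C)\times\operatorname{Hom}(C,X)\to E/Ez=\kappa.$$
Its two kernels consist of the morphisms that are not split epimorphisms and not split monomorphisms, respectively. Let $V^0X$ be the quotient of $\operatorname{Hom}(C,X)$ by its kernel. The corresponding quotient of $\operatorname{Hom}(X,C)$ is the dual space $(V^0X)^*$. Put $V^nX=V^0\Sigma^nX$.

The space $V^nX$ is nonzero only if $C$ is a summand of $\Sigma^nX$. Since $C$ has exactly two nonzero cohomology modules, $VX$ has finite total dimension, $V$ vanishes on modules, and $VC=\kappa$ in degree $0$.

For $f:\Sigma^nX\to C$ and $g:C\to\Sigma^nY$, define $\zeta$ on the map $\bar g\otimes\bar f:V^nX\to V^nY$ by
$$\zeta(\bar g\otimes\bar f)=\Sigma^{-n}(gzf).$$
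By Lemma 3.1 and the commutativity of $E$, this extends to a well-defined additive map. It is compatible with shifts and satisfies the first identity of (2.1). A split monomorphism $C\to\Sigma^nC$ is an isomorphism, so it cannot factor through $\Sigma^nz$. Hence $Vz=0$, which gives the second identity.

Theorem 2.2 therefore applies. In $\mathcal S_W$ the object $C$ is still a cone of $\epsilon:\Lambda\to\Lambda$, because $V$ kills all three maps of the cone triangle. Moreover
$$(0,\varpi)=(z,0)=\hat z\ne0\quad\text{in }\operatorname{End}_{\mathcal S_W}(C).$$
We use two choices of $W$.

**(I)** Take $\kappa=\mathbb F_p$, $W=\mathbb Z/p^2$ and $\varpi=p$. Let $\Lambda$ be $\mathbb F_p[\epsilon]/(\epsilon^2)$, or $\mathbb Z/p^2$ with $\epsilon=p$. In both cases $pE=0$, whereas in $\mathcal S_W$
$$p\cdot\mathrm{id}_C=(0,p)=\hat z\neq0.\tag{3.1}$$
All Hom-sets are finite by (2.2).

**(II)** For a field $k$, take $\kappa=k(x,y)$ and $\Lambda=\kappa[\epsilon]/(\epsilon^2)$. Let $W=\kappa\oplus\kappa\varpi$ with product
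$$(a+a'\varpi)(b+b'\varpi)=ab+(ab'+a'b+\partial_xa\,\partial_yb)\varpi.$$
By the Leibniz rule this is an associative $k$-algebra, so $\mathcal S_W$ is $k$-linear. The endomorphisms $(x\,\mathrm{id}_C,x)$ and $(y\,\mathrm{id}_C,y)$ have commutator $(0,\varpi)\ne0$.

In both cases the ring $\operatorname{End}_{\mathcal S_W}(C)$ is not isomorphic to $E$.

*Proof of Theorem B.* Let $\mathcal T=K^b(\operatorname{proj}\Lambda)_W$ in either case. By Lemma 2.3 it has a bounded weight structure with heart $H\simeq\operatorname{proj}\Lambda$. By (2.2), $\operatorname{Hom}(H,\Sigma^nH)=0$ for $n\ne0$.

Suppose a strong weight complex functor exists, and let $t$ be as in Lemma 1.1. Then $t$ is bijective on $\operatorname{Hom}(P,\Sigma^nP')$ for all $P,P'\in H$ and all $n$. Since $H$ generates $\mathcal T$, the five lemma shows that $t$ is fully faithful. By exactness, $tC$ is a cone of $\epsilon$ in $K(H)$. Thus $\operatorname{End}_{\mathcal T}(C)\cong E$, a contradiction. ∎

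*Proof of Theorem C.* Use case (I).

For part 1, take the category $\mathcal T$ just constructed, with $\Lambda=\mathbb F_p[\epsilon]/(\epsilon^2)$. It is generated by the tilting object $\Lambda$, but by (3.1) it is not $\mathbb F_p$-linear.

For part 2, take $\mathcal D=D^b(\operatorname{mod}\Lambda)_W$ with the t-structure of Lemma 2.3. An exact extension of the inclusion of the heart would send $C$ to an object isomorphic to $C$. But $p\cdot \mathrm{id}_C$ is zero in the source and nonzero in the target.

For part 3, take $X=\Lambda=\mathbb Z/p^2$. Then $X/p=C$, and (3.1) applies. ∎

## 4. Shifts and cones in an f-category

Let $\mathcal F$ be an f-category over $\mathcal T$. We use the following facts from [S, Props. 6.4, 6.6 and §6.5]. None of them depends on (fcat7).

**(F1)** There are triangulated subcategories $\mathcal F(I)$ for intervals $I\subset\mathbb Z$, and each object lies in $\mathcal F(I)$ for some finite $I$. We have $\operatorname{Hom}(\mathcal F(>n),\mathcal F(\le n))=0$. There are exact truncation functors, with natural triangles $\sigma_{>n}X\to X\to\sigma_{\le n}X\to\Sigma\sigma_{>n}X$.

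**(F2)** There is an exact functor $\omega:\mathcal F\to\mathcal T$ that is an equivalence on each $\mathcal F([n,n])$. It is bijective on $\operatorname{Hom}(X,Y)$ when $X\in\mathcal F(\le n)$ and $Y\in\mathcal F(\ge n)$.

**(F3)** Put
$$X^n=\Sigma^n\omega\sigma_{\le n}\sigma_{\ge n}X,\qquad U^nX=\Sigma^n\omega\sigma_{\ge n}X,\qquad L^nX=\Sigma^n\omega\sigma_{\le n}X.$$
These functors preserve triangles up to sign. We have $X\in\mathcal F(I)$ if and only if $X^n=0$ for all $n\notin I$. There are natural triangles
$$U^nX\to X^n\to U^{n+1}X\to\Sigma U^nX,\qquad L^{n-1}X\to X^n\to L^nX\to\Sigma L^{n-1}X.$$
The two composites $X^n\to X^{n+1}$, through $U^{n+1}X$ and through $L^nX$, agree. They make the *terms* $X^n$ into a bounded complex $cX$ over $\mathcal T$.

We also use the following form of the octahedral axiom [N, Lemma 1.4.3], and its dual.

**(O)** Given triangles $X\to Y\to Z\to\Sigma X$ and $X\to Y'\to Z'\to\Sigma X$, any map $Y\to Y'$ under $X$ extends to a morphism of triangles whose middle square yields a triangle $Y\to Y'\oplus Z\to Z'\to\Sigma Y$. Its last map is, up to a fixed sign, the composite $Z'\to\Sigma X\to\Sigma Y$.

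### Discs

Let $\mathcal D_n$ be the triangulated subcategory of objects $D\in\mathcal F([n-1,n])$ with $\omega D=0$. We call these objects *discs*. By (F3), the differential $D^{n-1}\to D^n$ of a disc is invertible. Every object of $\mathcal T$ occurs as $D^n$, up to isomorphism: use (F2) to lift an identity map to a morphism from $\mathcal F([n-1,n-1])$ to $\mathcal F([n,n])$, and take its cone.

**Lemma 4.1.** *For $D\in\mathcal D_n$ and $X\in\mathcal F$, taking terms gives bijections*
$$\operatorname{Hom}(D,X)\cong\operatorname{Hom}(D^{n-1},X^{n-1}),\qquad\operatorname{Hom}(X,D)\cong\operatorname{Hom}(X^n,D^n).$$

*Proof.* By the five lemma we may assume $X\in\mathcal F([j,j])$. In the first formula, both sides vanish for $j<n-1$ by (F1), and for $j\ge n$ by (F2). For $j=n-1$ we have $\operatorname{Hom}(D,X)=\operatorname{Hom}(\sigma_{\le n-1}D,X)$, and (F2) applies. The second formula is dual. ∎

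So the inclusion of $\mathcal D_n$ has a left adjoint $J_n$, whose unit $\iota_n$ is invertible in degree $n$. The resulting semiorthogonal decomposition gives an exact functor $R_n$ and natural triangles
$$R_nX\xrightarrow{\rho_n}X\xrightarrow{\iota_n}J_nX\to\Sigma R_nX.$$
Here $(R_nX)^n=0$. The map $\rho_n$ is invertible in degrees other than $n-1$ and $n$, and $\omega\rho_n$ is invertible.

### The shift

For $I=[i,j]$, put $R_I=R_j\cdots R_i$ and $J_I=\bigoplus_{n\in I}J_n$. Let $\rho_I:R_I\to\mathrm{id}$ and $\iota_I:\mathrm{id}\to J_I$ be the evident maps. For $n\in I$ there is a connecting map
$$J_nX\cong J_nR_{[i,n-1]}X\to\Sigma R_{[i,n]}X.$$
It lifts uniquely to $\Sigma R_IX$, because $\operatorname{Hom}(\mathcal D_n,\mathcal D_{n'})=0$ for $n'>n$. These lifts form a natural map $\pi_I:J_IX\to\Sigma R_IX$.

**Lemma 4.2.** *The sequence $R_IX\xrightarrow{\rho_I}X\xrightarrow{\iota_I}J_IX\xrightarrow{\pi_I}\Sigma R_IX$ is a triangle.*

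*Proof.* Use induction on $j$, and put $I'=[i,j-1]$. Let $Y$ be a cone of $\rho_I$. The octahedron on $R_IX\to R_{I'}X\to X$ gives a triangle $J_jX\to Y\to J_{I'}X\to\Sigma J_jX$. Its last map vanishes, so $Y\cong J_jX\oplus J_{I'}X$.

By the relations in the octahedron, $Y\to\Sigma R_IX$ is the connecting map on $J_jX$ and lifts $\pi_{I'}$ on $J_{I'}X$. So it equals $\pi_I$. The map $X\to Y$ has second component $\iota_{I'}$. Its first component agrees with $\iota_j$ after composition with $\rho_{I'}$. Since $\rho_{I'}$ is invertible in degree $j$, that component equals $\iota_j$ by Lemma 4.1. ∎

For $X\in\mathcal F([a,b])$, the factors of $R_I$ with index outside $[a,b]$ act trivially. So the definitions and Lemma 4.2 extend to infinite intervals. We omit the subscript when $I=\mathbb Z$, and put
$$X\langle1\rangle=\Sigma RX.$$

Identify both terms of $J_nX$ with $X^n$, using $\iota_n$ and the differential. Then $(JX)^n=X^n\oplus X^{n+1}$ and $\iota^n=\binom1d$. By Lemma 4.2, $\rho^n=0$, and there is a unique identification $X\langle1\rangle^n=X^{n+1}$ under which $\pi^n=(-d,\,1)$. The differential becomes $-d$. We obtain natural isomorphisms
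$$c(X\langle1\rangle)\cong(cX)[1],\qquad \Sigma\omega\rho:\ \omega(X\langle1\rangle)\cong\Sigma\omega X.\tag{4.1}$$

Now split $\mathbb Z$ into $A=(-\infty,\ell]$ and $B=[\ell+1,\infty)$, so that $R=R_BR_A$. The map $\rho_A$ is invertible in degrees $>\ell$. Applying Lemma 4.2 for $B$ to $R_AX$ therefore gives a natural triangle
$$RX\xrightarrow{\beta}R_AX\xrightarrow{\iota_B\rho_A}J_BX\xrightarrow{\pi}X\langle1\rangle.\tag{4.2}$$
Here $\rho_A\beta=\rho$ and $\pi_A=\Sigma\beta\circ\pi|_{J_AX}$. The map $\beta$ is invertible in degrees $<\ell$.

### Filtered cones

A *filtered cone* of $m:M\to N$ is a triangle
$$RM\xrightarrow{m\rho}N\xrightarrow uQ\xrightarrow vM\langle1\rangle.$$
Since $\rho^n=0$, each sequence $0\to N^n\to Q^n\to M^{n+1}\to0$ is split exact. A *splitting over an interval $G$* is a family of sections $e^n:M^{n+1}\to Q^n$, for $n\in G$, such that
$$de^n+e^{n+1}d=um\qquad(n,n+1\in G).$$
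Equivalently, it identifies $cQ$ in these degrees with the mapping cone of $cm$, compatibly with $u$ and $v$.

The next lemma takes the place of (fcat7).

**Lemma 4.3.**

*(a) Every filtered cone has a splitting over $\mathbb Z$.*

*(b) Let $Q,Q'$ be filtered cones of $m:M\to N$ and $m':M'\to N'$. Suppose $\mu:M\to M'$ and $\nu:N\to N'$ satisfy $m'\mu=\nu m$. Let $G$ be a half-line. Then there are a morphism $q:Q\to Q'$ and splittings of $Q$ and $Q'$ over $G$ such that:*

1. *the maps $qu-u'\nu$ and $v'q-\mu\langle1\rangle v$ are killed by $c$, and factor through finite sums of discs lying in $\mathcal F(G)$;*
2. *for $n\in G$, we have $q^n=\nu^n\oplus\mu^{n+1}$ with respect to the splittings.*

*Proof.* First let $G=[\ell,\infty)$. Apply (O) to the triangle (4.2) for $M$, the filtered cone, and the map $m\rho_A$. We get $\tau:J_BM\to Q$ with $v\tau=\pi$, and a triangle
$$R_AM\xrightarrow{\binom{m\rho_A}{\iota_B\rho_A}}N\oplus J_BM\xrightarrow{(u,\,-\tau)}Q\xrightarrow{\pm\Sigma\beta\circ v}\Sigma R_AM.$$
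For $n\ge\ell$, let $e^n$ be the degree $n$ part of $\tau|_{J_{n+1}M}$. It is a section of $v^n$. In degrees $>\ell$ the map $\rho_A$ is invertible, so $um=\tau\iota_B$ there. This says that $e$ is a splitting over $G$. Taking $\ell\ll0$ proves (a).

Form the same triangle for $m'$. The first map is natural in $m$, so TR3 gives $q$ with
$$qu=u'\nu,\qquad q\tau=\tau'J_B\mu,\qquad\Sigma\beta\circ(v'q-\mu\langle1\rangle v)=0.$$
The first two equations give assertion 2. By the third, $v'q-\mu\langle1\rangle v$ factors through $J_BM'\in\mathcal F(G)$, so it vanishes in degrees outside $G$. It vanishes in degrees in $G$ by assertion 2.

Now let $G=A=(-\infty,\ell]$. We have $m\rho=\rho_A\circ\beta\circ Rm$. Put $\gamma=\Sigma\beta\circ m\langle1\rangle$. Apply the dual of (O) to the filtered cone and the triangle of Lemma 4.2 for $A$ and $N$. We get $\phi:Q\to J_AN$ with $\phi u=\iota_A$, and a triangle
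$$R_AN\xrightarrow{\pm u\rho_A}Q\xrightarrow{\binom\phi v}J_AN\oplus M\langle1\rangle\xrightarrow{(\pi_A,\,-\gamma)}\Sigma R_AN.$$
For $n\le\ell$, the $J_n$-component of $\phi$ gives a retraction $r^n:Q^n\to N^n$ of $u^n$. In degrees $n<\ell$ the map $\beta$ is invertible, so the relation $\pi_A\phi=\gamma v$ reads
$$r^{n+1}d-dr^n=m^{n+1}v^n.$$
Hence the sections complementary to the $r^n$ form a splitting over $G$.

The last map of this triangle is natural in $m$, so TR3 gives $q$ with
$$v'q=\mu\langle1\rangle v,\qquad\phi'q=(J_A\nu)\phi,\qquad(qu-u'\nu)\rho_A=0.$$
Thus $qu-u'\nu$ factors through $J_AN\in\mathcal F(G)$, and we conclude as before. ∎

## 5. Construction of the functor

Fix an arbitrary weight structure on $\mathcal T$. Filtrations in $\mathcal F$ are finite, so we describe an object of $\mathcal T$ by a compatible system of longer and longer filtrations. Consider the intervals
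$$I_0=[0,0],\quad I_1=[0,1],\quad I_2=[-1,1],\quad I_3=[-1,2],\ \dots,$$
which grow by alternating *right steps* and *left steps*. Let $\mathcal F_k$ be the Verdier quotient of $\mathcal F$ by all $\mathcal D_n$ with $[n-1,n]\not\subset I_k$. There are quotient functors $\mathcal F_{k+1}\to\mathcal F_k$. From now on we write $I_k=[a,b]$.

**Lemma 5.1.** *The functor $\mathcal F(I_k)\to\mathcal F_k$ is an equivalence.*

*Proof.* Let $\mathcal N^+$ be generated by the $\mathcal D_n$ with $n>b$, and $\mathcal N^-$ by those with $n\le a$. The functor $R_n$ takes $\mathcal F(\le n)$ into $\mathcal F(\le n-1)$. So every object receives a map from an object of $\mathcal F(\le b)$ with cone in $\mathcal N^+$. Also $\operatorname{Hom}(\mathcal F(\le b),\mathcal N^+)=0$ by Lemma 4.1. Hence $\mathcal F(\le b)\simeq\mathcal F/\mathcal N^+$. The dual argument inside $\mathcal F(\le b)$ gives $\mathcal F([a,b])\simeq\mathcal F(\le b)/\mathcal N^-$. ∎

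The functors $L^{n-1}$ and $U^n$ vanish on $\mathcal D_j$ for $j\ne n$, so they descend to $\mathcal F_k$ for $a<n\le b$. The functor $\omega$ also descends, and so do the terms $X^n$ for $a<n<b$.

Call $X$ *$[a,b]$-pure* if
$$L^{n-1}X\in\mathcal T^{w\le0}\quad\text{and}\quad U^nX\in\mathcal T^{w\ge0}\qquad(a<n\le b).$$
Purity is preserved by extensions and by shrinking the interval. For $X\in\mathcal F([a,b])$ with $a<b$, the triangles in (F3) show that purity is equivalent to
$$X^a\in\mathcal T^{w\le0},\qquad X^n\in H\ \ (a<n<b),\qquad X^b\in\mathcal T^{w\ge0}.\tag{5.1}$$
Let $\mathcal P_k\subset\mathcal F_k$ be the full subcategory of $I_k$-pure objects. Note that $\omega:\mathcal P_0=\mathcal F_0\to\mathcal T$ is an equivalence.

**Lemma 5.2.** *The functor $\mathcal P_{k+1}\to\mathcal P_k$ is full and essentially surjective. Every morphism that it kills factors through a disc with terms in $H$. This disc lies in $\mathcal D_{b+1}$ for a right step and in $\mathcal D_a$ for a left step.*

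*Proof.* We treat a right step; a left step is dual. Under Lemma 5.1 the functor is $R_{b+1}:\mathcal F([a,b+1])\to\mathcal F([a,b])$.

Let $X\in\mathcal F([a,b])$ be pure. Choose a weight decomposition $Z\to X^b\to P\to\Sigma Z$ with $\Sigma Z\in\mathcal T^{w\ge0}$ and $P\in\mathcal T^{w\le0}$. If $a<b$, then $P\in H$. By Lemma 4.1, the map $Z\to X^b$ comes from a map $D\to X$ with $D\in\mathcal D_{b+1}$. Its cone has terms $P$ and $\Sigma Z$ in degrees $b$ and $b+1$, and the other terms are unchanged. So the cone is $I_{k+1}$-pure, and it is isomorphic to $X$ in $\mathcal F_k$.

For pure $X,Y\in\mathcal F([a,b+1])$, we have $\operatorname{Hom}(R_{b+1}X,Y)=\operatorname{Hom}(R_{b+1}X,R_{b+1}Y)$. Lemma 4.1 then gives an exact sequence
$$\operatorname{Hom}(X^{b+1},Y^b)\to\operatorname{Hom}(X,Y)\to\operatorname{Hom}(R_{b+1}X,R_{b+1}Y)\to\operatorname{Hom}(X^{b+1},\Sigma Y^b).$$
The last group vanishes by (1.1), which proves fullness. An element of the first group factors through some $P\in H$. So the corresponding map $J_{b+1}X\to Y$ factors through a disc with terms $P$. ∎

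A *presentation* is a sequence of objects $X_k\in\mathcal P_k$ with isomorphisms $X_{k+1}\cong X_k$ in $\mathcal F_k$. Presentations and compatible sequences of morphisms form an additive category $\mathcal P$. An object of $\mathcal F$ with all terms in $H$ defines a constant presentation.

By Lemma 5.2, each functor $\mathcal P\to\mathcal P_k$ is full and essentially surjective. In particular this holds for $\omega:\mathcal P\to\mathcal T$. For a presentation $X$ and fixed $n$, the objects $X_k^n$, $U^nX_k$ and $L^nX_k$ are independent of $k\gg0$. We denote them by $X^n$, $U^nX$ and $L^nX$. The $X^n$ form a complex $cX$ over $H$, possibly unbounded, which is functorial in $X$.

**Lemma 5.3.** *If $f:X\to Y$ in $\mathcal P$ satisfies $\omega f=0$, then $cf$ is null-homotopic.*

*Proof.* Put $f^{(0)}=f$, which vanishes in $\mathcal P_0$. Suppose $f^{(k)}$ vanishes in $\mathcal P_k$. Its component in $\mathcal P_{k+1}$ factors through a disc $D\in\mathcal D_{n(k)}$ as in Lemma 5.2. By fullness, the two factors lift to morphisms of presentations $X\to D\to Y$. Let $g_k$ be their composite. Then $f^{(k+1)}=f^{(k)}-g_k$ vanishes in $\mathcal P_{k+1}$.

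In each degree, $cf^{(k)}$ is zero for $k\gg0$. So $cf=\sum_k cg_k$, and this sum is finite in each degree. Each $cg_k$ has a null-homotopy whose only component is a map $X^{n(k)}\to Y^{n(k)-1}$. The integers $n(k)$ are distinct, so these components form a null-homotopy of $cf$. ∎

Consequently there is an additive functor
$$t:\mathcal T\to K(H)\qquad\text{with}\qquad t\omega\cong c .$$
Constant presentations concentrated in degree $0$ show that $t|_H$ is isomorphic to the inclusion.

To present an object of $\mathcal T^{w\le0}$, we can take $Z=0$ at every right step in the proof of Lemma 5.2. The resulting complex vanishes in positive degrees. For an object of $\mathcal T^{w\ge0}$, we can likewise take every left step to be trivial, and the complex vanishes in negative degrees. So $t$ preserves both halves of the weight structure.

## 6. Exactness

By (4.1), $\langle1\rangle$ takes $\mathcal D_n$ into $\mathcal D_{n-1}$, so it induces functors $\mathcal F_{k+2}\to\mathcal F_k$. By (4.1) and (5.1), these take $\mathcal P_{k+2}$ into $\mathcal P_k$. We get an endofunctor of $\mathcal P$ given by
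$$(X\langle1\rangle)_k=X_{k+2}\langle1\rangle,$$
for which (4.1) still holds. Since $\omega:\mathcal P\to\mathcal T$ is full and essentially surjective, (4.1) descends to a natural isomorphism $t\Sigma\cong[1]t$.

It remains to show that $t$ preserves triangles. Lemma 4.3 identifies a mapping cone on each finite interval, and we must make these identifications compatible.

Let $m:M\to N$ be a morphism in $\mathcal P$. By Lemma 5.1 we may assume that each $m_k:M_k\to N_k$ lies in $\mathcal F(I_k)$. At a right step, the structure isomorphism is represented in $\mathcal F$ by
$$M_k\cong R_{b+1}M_{k+1}\to M_{k+1},$$
which is invertible in degrees $<b$. At a left step it is represented by a map $M_{k+1}\to M_k$ that is invertible in degrees $>a$. The same holds for $N$. By Lemma 5.1, these maps commute with $m_k$ and $m_{k+1}$ in $\mathcal F$.

From now on let $k\ge4$. Then
$$cM_k=(L^aM\to M^{a+1}\to\cdots\to M^{b-1}\to U^bM),$$
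and similarly for $N$. Put $I_k^\circ=[a+1,b-2]$.

For complexes $X$ and $Y$, a *cycle from $X$ to $Y$ on an interval $G$* is a family $h^n:X^{n+1}\to Y^n$, for $n\in G$, with
$$dh^n+h^{n+1}d=0\qquad(n,n+1\in G).$$
If $e$ is a splitting over $G$, the other splittings over $G$ are exactly the $e+uh$ with $h$ a cycle.

Say that a map $M^{n+1}\to N^n$ *extends to the right* if it is the $n$-th component of a cycle from $cM$ to $cN$ on $[n,\infty)$. Define *extends to the left* using $(-\infty,n]$. Both properties are preserved by sums.

**Lemma 6.1.** *Let $n\in I_k^\circ$. If $h$ is a cycle from $cM_k$ to $cN_k$ on $[n,\infty)$, then $h^n$ extends to the right. If $h$ is such a cycle on $(-\infty,n]$, then $h^n$ extends to the left.*

*Proof.* We prove the first claim; the second is dual. Suppose $g^j:U^{j+1}M\to N^j$ has zero composite with $N^j\to U^{j+1}N$. By (1.1) and (F3), it extends along $U^{j+1}M\to M^{j+1}$ to a map $\tilde h^j:M^{j+1}\to N^j$.

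The composite $M^{j+1}\to N^j\to U^{j+1}N$ kills $U^{j+1}M$. So it factors through a map $y:U^{j+2}M\to U^{j+1}N$. Let $g^{j+1}$ be the composite of $-y$ with $U^{j+1}N\to N^{j+1}$. It satisfies the same hypothesis as $g^j$, so we can iterate. By construction, $d\tilde h^j+\tilde h^{j+1}d=0$.

Since $h^b=0$, we can start with $g^{b-1}=h^{b-1}$. Then $h^n,\dots,h^{b-2},\tilde h^{b-1},\tilde h^b,\dots$ is the required cycle. ∎

*Proof of Theorem A.* For each $k\geq4$, choose a filtered cone $Q_k$ of $m_k$ and a splitting $e_k$ over $\mathbb Z$.

**Step 1: the cones form a presentation.** Apply Lemma 4.3(b) as follows.

- At a right step, take $G=[b-2,\infty)$ and obtain $q_k:Q_k\to Q_{k+1}$.
- At a left step, take $G=(-\infty,a+1]$ and obtain $q_k:Q_{k+1}\to Q_k$.

Since $I_{k-4}=[a+2,b-2]$, the discs lying in $\mathcal F(G)$ vanish in $\mathcal F_{k-4}$. There $q_k$ is part of a morphism of triangles whose other two components are invertible, so it is invertible. The object $Q_k$ is $I_{k-4}$-pure, being an extension of $M_k\langle1\rangle$ by $N_k$.

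Thus $Q=(Q_{k+4})_{k\ge0}$ is a presentation, with morphisms $N\xrightarrow uQ\xrightarrow vM\langle1\rangle$ in $\mathcal P$. Applying $\omega$ and (4.1) gives a triangle
$$\omega M\xrightarrow{\omega m}\omega N\to\omega Q\to\Sigma\omega M.\tag{6.1}$$

By Lemma 4.3(b)(1), each $cq_k$ is a morphism of degreewise split short exact sequences of complexes. It is therefore invertible in the degrees $I_k^\circ$. In these degrees the sequence for $Q_k$ is identified with
$$0\to cN\to cQ\to(cM)[1]\to0.\tag{6.2}$$
So $e_k$ gives a splitting of (6.2) over $I_k^\circ$. Write $e_{k+1}-e_k=uh_k$, where $h_k$ is a cycle from $cM$ to $cN$ on $I_k^\circ$.

**Step 2: each $h_k$ extends to a cycle on $\mathbb Z$.** Consider a right step. Let $f$ and $f'$ be the splittings of $Q_k$ and $Q_{k+1}$ over $[b-2,\infty)$ provided by Lemma 4.3(b). They agree in degree $b-2$, so
$$uh_k^{b-2}=(e_{k+1}-f')^{b-2}+(f-e_k)^{b-2}.$$
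Lemma 6.1, applied for $k+1$ and for $k$, shows that $h_k^{b-2}$ extends to the right.

In all degrees $\le b-2$, the map $cq_k$ is an isomorphism between the sequences for $Q_k$ and $Q_{k+1}$. So $e_{k+1}-e_k$ comes from a cycle from $cM_k$ to $cN_k$ on $(-\infty,b-2]$. By Lemma 6.1, $h_k^{a+1}$ extends to the left. Attaching the two extensions to $h_k$ gives a cycle on $\mathbb Z$.

At a left step the two ends exchange roles. The auxiliary splittings over $(-\infty,a+1]$ agree in degree $a+1$, so $h_k^{a+1}$ extends to the left. The map $cq_k$ is an isomorphism of sequences in all degrees $\ge a+1$, so $h_k^{b-2}$ extends to the right.

**Step 3: conclusion.** Let $\bar h_k$ be a cycle on $\mathbb Z$ extending $h_k$. The splittings
$$e_k-u(\bar h_4+\dots+\bar h_{k-1})\quad\text{over }I_k^\circ$$
are compatible under restriction. The intervals $I_k^\circ$ exhaust $\mathbb Z$, so together they give a splitting of (6.2) over $\mathbb Z$. Hence $cM\to cN\to cQ\to(cM)[1]$ is isomorphic to the mapping cone triangle of $cm$.

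Thus $t$ takes (6.1) to a triangle. Every triangle of $\mathcal T$ is isomorphic to one of the form (6.1), because $\omega:\mathcal P\to\mathcal T$ is full and essentially surjective. So $t$ is exact. By Section 5 it is weight-exact and restricts to the inclusion on $H$. Lemma 1.1 completes the proof. ∎
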